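\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\G{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\mob{{\rm Mob}}
\def\diff{{\rm Diff}^+(S^1)}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\se{{\mathsf e}}
\def\sff{{\mathsf f}}
\def\sg{{\mathsf g}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{DIFFEOMORPHISM SYMMETRY FROM FINITE JONES INDEX}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be a M\"obius covariant net of von Neumann algebras on the circle. We prove that if $\A$ is completely rational, then it is diffeomorphism covariant, and so has a stress-energy tensor. More precisely, a strongly additive net is diffeomorphism covariant if and only if it is split and its two-interval inclusions admit operator-valued weights. In two spacetime dimensions we prove that the split property and Haag duality for pairs of double cones force global conformal symmetry to extend to both chiral diffeomorphism groups. No pointlike fields, trace class condition or finiteness of entropy are assumed.
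\end{abstract}

\section{Introduction}

Let $\A$ be a M\"obius covariant net on $S^1$. Four points cut the circle into consecutive intervals $I_1,\dots,I_4$, and locality gives the two-interval inclusion
\begin{equation}\label{two}
\A(I_1)\vee\A(I_3)\ \subset\ \big(\A(I_2)\vee\A(I_4)\big)' .
\end{equation}
The net is \emph{completely rational} if it is split and strongly additive and (\ref{two}) has finite Jones index \cite{KLM}. These conditions concern only the relative position of the local algebras. Much of the theory uses a further axiom, covariance under $\diff$. This axiom supplies the Virasoro subnet and the central charge, on which the classification in \cite{KL} and the passage to vertex operator algebras in \cite{HT} depend. It does not follow from M\"obius covariance. The known counterexamples lack either strong additivity \cite{GLW,Koster} or the split property \cite{CW}, and it is an old question whether a completely rational one exists.

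In this paper we prove that \emph{every completely rational net is diffeomorphism covariant} (Corollary \ref{rational}). This follows from an exact criterion, Theorem \ref{main}: a strongly additive net is diffeomorphism covariant if and only if it is split and the inclusions (\ref{two}) admit operator-valued weights. We do not decide whether the last condition is automatic for split, strongly additive nets.

The result extends to two spacetime dimensions (Theorem \ref{twodim}). There, the split property and Haag duality for pairs of double cones imply covariance under both chiral diffeomorphism groups. Nothing is assumed about chiral observables, not even that there are any, so this statement is not confined to rational models.

Our starting point was the study of intersections of subfactors. Jones and Xu \cite{JX} characterized when finitely many finite index subfactors have an intersection of finite index. In applying this to nets they needed the identity $e=\bigwedge e_i$ for the Jones projections, and they worked with subnets containing the unitaries that implement localized diffeomorphisms. Carpi \cite{Carpi} showed by modular theory that the identity always holds. Corollary \ref{intersection} shows that in a completely rational net those unitaries also exist automatically, and lie in every finite index subnet.

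The proof has three steps. First, a spatial derivative for (\ref{two}) implements a flow made of four M\"obius pieces. Second, we show that the vacuum is H\"older continuous along this flow. For this we determine the phases in the relations among such flows, which obey the five-term equation of the dilogarithm, and compare them with a one-sided spectral bound for Connes cocycles. Third, a dyadic approximation leads to all smooth diffeomorphisms.

Several ingredients come from earlier work. Carpi and Weiner \cite{CW} used the four-piece flows to prove that the diffeomorphism symmetry is unique when it exists. A modular origin for this symmetry was proposed by Schroer and Wiesbrock \cite{SW}, and combinations of modular Hamiltonians are used as Virasoro generators, at a physical level of rigour, in \cite{KLLMS}. We describe piecewise M\"obius maps by Penner's $\lambda$-lengths \cite{Penner,MP}. The relation between pentagons and the dilogarithm is familiar from \cite{FG}, and our cluster estimate adapts an argument of Fredenhagen and J\"or\ss\ \cite{FJ}.

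\section{Preliminaries and notations}

A \emph{M\"obius covariant net} assigns to each open nondense interval $I\subset S^1$ a von Neumann algebra $\A(I)$ on a separable Hilbert space $\HH$. It is isotonous, local, and covariant under a strongly continuous unitary representation $U$ of $\mob={\rm PSL}(2,\RR)$ with positive rotation generator $L_0$. The invariant vectors are the multiples of a cyclic unit vector $\Omega$. We put $\omega=(\Omega,\cdot\,\Omega)$.

The following consequences are standard \cite{BGL,FJ,GL}. Each $\A(I)$ is a factor with $\Omega$ cyclic and separating, and $\A(I)'=\A(I')$, where $I'$ is the complementary interval. The net is continuous from inside and from outside. The modular group of $(\A(I),\omega)$ is $\Ad U(g_t)$, where $g_t\in\mob$ fixes the endpoints of $I$ and has derivative $e^{-2\pi t}$ at the initial one. The modular conjugation $J$ of a half circle acts on $\A$ and on $U$ as the corresponding reflection $r$.

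The net is \emph{split} if $\A(I)\vee\A(K)$ is naturally isomorphic to $\A(I)\otimes\A(K)$ when $\bar I\cap\bar K=\emptyset$. It is \emph{strongly additive} if $\A(I)$ is generated by the algebras of the two components of $I\setminus\{x\}$, for every $x\in I$. It is \emph{diffeomorphism covariant} if $U$ extends to a continuous homomorphism $\diff\to PU(\HH)$ such that $\Ad U(\gamma)$ maps $\A(I)$ onto $\A(\gamma I)$, and is trivial on $\A(I)$ when $\gamma$ is trivial on $I$. Here $PU(\HH)$ has the quotient of the strong topology and is a Polish group.

We use two theorems on normal semifinite faithful (n.s.f.) weights.
\begin{itemize}
\item[(W1)] Let $\chi$ be an n.s.f. weight on $M'$. For each n.s.f. weight $\psi$ on $M$, the unitary group $(d\psi/d\chi)^{it}$ implements $\sigma^\psi_t$ on $M$ and $\sigma^\chi_{-t}$ on $M'$. Every continuous one-parameter unitary group implementing $\sigma^\chi_{-t}$ on $M'$ has this form \cite{Connes}.
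\item[(W2)] Let $\varphi$ be an n.s.f. weight on $N\subset M$. There is an n.s.f. operator-valued weight from $M$ to $N$ if and only if $\sigma^\varphi$ is the restriction of the modular group of an n.s.f. weight on $M$ \cite{Haagerup}.
\end{itemize}
Faithful normal conditional expectations are examples of such operator-valued weights.

\medskip
Let $\G$ be the group of orientation preserving $C^1$ diffeomorphisms of $S^1$ which are M\"obius away from finitely many \emph{break points}. A \emph{decorated point} is a pair $(x,h)\in S^1\times(0,\infty)$, on which $\gamma$ acts by $(x,h)\mapsto(\gamma x,\gamma'(x)h)$. The \emph{$\lambda$-length} of $(x,h),(y,k)$ is $|x-y|/\sqrt{hk}$. Under $\gamma$ its logarithm changes by
\[
\ell_\gamma(x,y)=\log\frac{|\gamma x-\gamma y|}{|x-y|\sqrt{\gamma'(x)\gamma'(y)}} .
\]
Two pairs with the same nonzero $\lambda$-length differ by a unique element of $\mob$. On an arc with decorated endpoints there is exactly one decorated point with prescribed $\lambda$-lengths to the endpoints. These two elementary facts have the following consequences. By a polygon we mean a cyclically ordered tuple of distinct points.
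\begin{itemize}
\item[(P1)] Two decorated polygons whose sides have the same $\lambda$-lengths are related by a unique element of $\G$ with break points among the vertices.
\item[(P2)] Fix the $\lambda$-lengths of the sides, and a triangulation. The logarithms $t_\se\in\RR$ of the $\lambda$-lengths of its diagonals $\se$ are global coordinates on these polygons modulo $\mob$.
\item[(P3)] An arc with decorated endpoints can be mapped onto any other by a $C^1$ map with two M\"obius pieces. The pieces depend continuously on the target, and are trivial when the target is the given arc.
\end{itemize}

For a quadrilateral $x=(x_1,x_2,x_3,x_4)$ let $\phi^x_t\in\G$ be the element which fixes the $x_j$, has no other break points, and has derivative $e^{-t}$ at $x_1,x_3$ and $e^t$ at $x_2,x_4$. We call this one-parameter group a \emph{flow}. The M\"obius class of $x$ is determined by
\[
a(x)=\log\frac{|x_2-x_3|\,|x_4-x_1|}{|x_1-x_2|\,|x_3-x_4|} .
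\]
Put $x^+=(x_2,x_3,x_4,x_1)$ and $rx=(rx_1,rx_4,rx_3,rx_2)$. Then $a(x^+)=a(rx)=-a(x)$, $\phi^{x^+}_t=\phi^x_{-t}$ and $\phi^{rx}_t=r\phi^x_tr$.

A diagonal $\se$ of a triangulation is the diagonal $x_1x_3$ of the quadrilateral $x$ formed by its two triangles. Put $a_\se=a(x)$. The flow $\phi^x_t$ adds $t$ to $t_\se$ and fixes the other coordinates. Hence $\G$ is generated by $\mob$ and the flows. Write $\partial_\se=\partial/\partial t_\se$, and write $\se\prec\sff$ if $\sff$ immediately follows $\se$ on the oriented boundary of a triangle. Then
\begin{equation}\label{shear}
\partial_\se a_\sff=1,\qquad \partial_\sff a_\se=-1\qquad(\se\prec\sff),
\end{equation}
and all other derivatives of this kind vanish.

Let $X$ be the space of pentagons $(x_m)_{m\in\ZZ/5}$ modulo $\mob$. A pentagon has exactly one decoration with prescribed side lengths, so decorations play no role here. Let $F_j(t)$ and $a_j$ be the flow and the invariant of $(x_{2j+1},\dots,x_{2j+4})$. When all sides have $\lambda$-length $1$, the number $e^{a_j}$ is the $\lambda$-length of $x_{2j-1}x_{2j+1}$. Ptolemy's theorem gives
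\begin{equation}\label{ptolemy}
a_{j-1}+a_{j+1}=\log(1+e^{a_j}).
\end{equation}
Each pair $(a_j,a_{j+1})$ identifies $X$ with $\RR^2$, and the area form $da_j\wedge da_{j+1}$ is independent of $j$. The flow $F_j(t)$ fixes $a_j$ and adds $\pm t$ to $a_{j\pm1}$. By (\ref{ptolemy}) it changes every $a_k$ by at most $|t|$, and on $X$
\begin{equation}\label{triangle}
F_{j-1}(t)F_{j+1}(t)=F_j\big(\rho(a_j,t)\big),\qquad
\rho(a,t)=\log\frac{1+e^a}{1+e^{a-t}} .
\end{equation}

For a unitary $W$ put $d(W)=(1-|\omega(W)|^2)^{1/2}$. This is the norm distance between the projections onto $\CC\Omega$ and $\CC W\Omega$. Thus $d$ is defined on $PU(\HH)$, is subadditive, satisfies $d(W^*)=d(W)$, and vanishes on $U(\mob)$. For distant intervals it is almost subadditive in square.

\begin{proposition}\label{cluster}
There is an absolute constant $C$ with the following property. Let $I$ have length $h$, and let $K$ be complementary to the concentric interval of length $Mh\le\pi$, where $M\ge2$. Then, for unitaries $Y\in\A(I)$ and $Z\in\A(K)$,
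\[
d(YZ)^2\le d(Y)^2+d(Z)^2+2CM^{-1}d(Y)d(Z).
\]
\end{proposition}
\begin{proof}
By a M\"obius transformation make $I$ and $K$ antipodal and of the same length $\epsilon$. Comparing cross ratios gives $\epsilon^2\le C/M$. Set
\[
f(z)=-\omega(Y)\omega(Z)+
\begin{cases}(Y^*\Omega,z^{L_0}Z\Omega),&|z|<1,\\ (Z^*\Omega,z^{-L_0}Y\Omega),&|z|>1.\end{cases}
\]
By locality, $f$ continues holomorphically across the unit circle outside the arc $|\arg z-\pi|\le\epsilon$. It is bounded by $d(Y)d(Z)$ and vanishes at $0$ and $\infty$. The maximum principle for $f(z)(1+z)^2/z$ gives
\[
|\omega(YZ)-\omega(Y)\omega(Z)|=|f(1)|\le\epsilon^2d(Y)d(Z).
\]
The claim follows, since $|\omega(Y)\omega(Z)|^2\ge1-d(Y)^2-d(Z)^2$.
\end{proof}

\section{Results}

\subsection{Flows and their phases}

A \emph{local $\G$-action} on $\A$ is a homomorphism $U:\G\to PU(\HH)$, extending the M\"obius representation, with the following properties.
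\begin{itemize}
\item[(G1)] $\Ad U(\gamma)$ maps $\A(I)$ onto $\A(\gamma I)$, and equals $\Ad U(g)$ on $\A(I)$ whenever $\gamma$ agrees on $I$ with $g\in\mob$.
\item[(G2)] Each map $t\mapsto U(\phi^x_t)$ is continuous.
\item[(G3)] $JU(\gamma)J=U(r\gamma r)$.
\end{itemize}

\begin{proposition}\label{action}
Let $\A$ be split and strongly additive, and suppose that each inclusion (\ref{two}) admits an n.s.f. operator-valued weight. Then $\A$ has a local $\G$-action.
\end{proposition}
\begin{proof}
Say that a unitary $W$ implements $\gamma\in\G$ if $\Ad W=\Ad U(g)$ on $\A(I)$ whenever $\gamma=g\in\mob$ on $I$. By strong additivity, it suffices to check this on the intervals of any one finite subdivision containing the break points. Hence implementers can be multiplied and inverted, and they map $\A(I)$ onto $\A(\gamma I)$. They are unique up to a phase, because the algebras of a subdivision generate ${\bf B}(\HH)$. Uniqueness also gives (G3).

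It remains to implement the flows continuously. Let $I_j=(x_j,x_{j+1})$ and $\omega_j=\omega|_{\A(I_j)}$, and write (\ref{two}) as $N\subset M$. By the split property, $\omega_1\otimes\omega_3$ and $\chi=\omega_2\otimes\omega_4$ are faithful normal states of $N$ and $M'$. By (W2), choose a weight $\psi$ on $M$ whose modular group extends that of $\omega_1\otimes\omega_3$. Then $(d\psi/d\chi)^{it}$ acts as $\sigma_t^{\omega_j}$ on $\A(I_j)$ for odd $j$, and as $\sigma_{-t}^{\omega_j}$ for even $j$. So it implements $\phi^x_{2\pi t}$.
\end{proof}

From now until Theorem \ref{main} we fix a net with a local $\G$-action, and write $d(\gamma)=d(U(\gamma))$. We do not use strong additivity, which is not available for the chiral nets that arise in two dimensions.

Identify $S^1$ with $\RR\cup\{\infty\}$, and put $I_+=(0,\infty)$ and $\delta_\tau(y)=e^\tau y$. For $\beta>-1$ let $\gamma_\beta=\phi^{(0,1,\infty,-1)}_{-\log(1+\beta)}$. Thus
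\[
\gamma_\beta(y)=\frac{(1+\beta)y}{1+\beta y}\quad(0<y\le1),\qquad
\gamma_\beta(y)=\frac{y+\beta}{1+\beta}\quad(y\ge1).
\]
On $\A(I_+)$ consider the faithful normal state $\omega_\beta=\omega\circ\Ad U(\gamma_\beta)$ and the Connes cocycle
\[
u^\beta_\tau=[D\omega_\beta:D\omega]_{-\tau/2\pi}.
\]
For $\tau>0$ we shall also use the variables
\begin{equation}\label{ws}
w=\log\big(1+(1+\beta)(e^\tau-1)\big),\qquad s=w-\tau ,
\end{equation}
which range over all pairs with $w>0$ and $s<w$.

\begin{lemma}\label{cocycle}
For $\tau>0$ the unitary $u^\beta_\tau$ represents $U(\delta_s\phi^x_s)$, where $x=(0,e^{\tau-w},e^\tau,\infty)$ and $a(x)=\log(e^w-1)$. The map $(x,t)\mapsto U(\phi^x_t)$ is jointly continuous.
\end{lemma}
\begin{proof}
Let $\zeta\in\G$ equal $\gamma_\beta^{-1}\delta_\tau\gamma_\beta\delta_{-\tau}$ on $I_+$ and the identity elsewhere. Its possible break points in $I_+$ are $e^{\tau-w}$ and $e^\tau$, with images $1$ and $e^w$. Hence $\delta_{-s}\zeta=\phi^x_s$. By (G1) and Haag duality, $U(\zeta)$ is represented in $\A(I_+)$. On this factor it induces the same automorphism as $u^\beta_\tau$, namely $\sigma^{\omega_\beta}_{-\tau/2\pi}\sigma^\omega_{\tau/2\pi}$. This proves the first assertion.

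By (G2), $\omega_\beta$ is norm continuous in $\beta$. So $u^\beta_\tau$ is jointly strongly continuous \cite[IX.1]{Takesaki}. By M\"obius covariance, this gives the second assertion for $t<\log(1+e^{a(x)})$. The group law gives it for all $t$.
\end{proof}

\begin{proposition}\label{phases}
There are one-parameter unitary groups $V_x(t)$ representing $U(\phi^x_t)$, jointly continuous in $(x,t)$, with
\begin{equation}\label{sym}
V_{gx}(t)=U(g)V_x(t)U(g)^*\quad(g\in\mob),\qquad V_{x^+}(t)=V_x(-t),
\end{equation}
and a real constant $c_0$, such that the following holds. Suppose that a pentagon is moved by successive flows $F_j$ whose composite is $g\in\mob$. Then the product of the corresponding unitaries $V$ is $e^{ic_0A}U(g)$, where $A$ is the signed area enclosed by the resulting loop in $X$.
\end{proposition}
\begin{proof}
\emph{Step 1: continuous lifts.} Choose $x(a)$ continuously with $a(x(a))=a$. Choose continuous representatives $W(a,t)$ of $U(\phi_t^{x(a)})$ with $W(a,0)=1$. For each $a$ there is a unique continuous real function $\theta_a$, vanishing at $0$ and $1$, for which $e^{i\theta_a(t)}W(a,t)$ is a one-parameter group. The defect $m_a(t,t')=\theta_a(t+t')-\theta_a(t)-\theta_a(t')$ is jointly continuous, being the continuous argument of the multiplier of $W$. Doubling a point where the maximum is attained shows that
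\[
\max_{[0,1]}|\theta_a-\theta_{a'}|\le2\max_{[0,1]^2}|m_a-m_{a'}|.
\]
So these groups depend continuously on $a$. Extend them to all $x$ by M\"obius covariance.

Any two such families differ by a factor $e^{itn(a(x))}$ with $n$ real and continuous, so the families form an affine space. The operations $V_x(t)\mapsto V_{x^+}(-t)$ and $V_x(t)\mapsto JV_{rx}(t)J$ generate a finite group of affine maps. By averaging, choose a family fixed by both. We may still modify it by any odd function $n$.

\emph{Step 2: commuting lifts.} Fix a decorated polygon $P_0$. Consider the pairs $(P,W)$, where $P$ has the same side lengths as $P_0$ and $W$ represents the element of $\G$ taking $P_0$ to $P$ as in (P1). Identify $(P,W)$ with $(gP,U(g)W)$ for $g\in\mob$. By Lemma \ref{cocycle} this gives a topological circle bundle $\LL$ over the coordinate space in (P2). Flows lift to $\LL$ by $(P,W)\mapsto(\phi^x_tP,V_x(t)W)$.

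Fix a triangulation. For each diagonal $\se$ choose a continuous section $\xi_\se$ invariant under its lifted flow. Write $\xi_\sff/\xi_\se=e^{iG_{\se\sff}}$ with $G_{\se\sff}$ real and continuous, and consider the distribution
\[
\kappa_{\se\sff}=\partial_\se\partial_\sff G_{\se\sff}.
\]
It is determined by the commutators of the two lifted flows, and vanishes exactly when they commute. Since $G_{\se\sff}+G_{\sff\sg}+G_{\sg\se}$ is constant,
\begin{equation}\label{bianchi}
\partial_\sg\kappa_{\se\sff}+\partial_\se\kappa_{\sff\sg}+\partial_\sff\kappa_{\sg\se}=0 .
\end{equation}
If $\se$ and $\sff$ do not bound a common triangle, their flows are, up to M\"obius factors, supported in complementary intervals. Then $\kappa_{\se\sff}=0$ by locality. If $\se\prec\sff$, the two flows involve only five vertices. Hence $\kappa_{\se\sff}=\kappa(a_\se,a_\sff)$ for a single distribution $\kappa$ on $\RR^2$, independent of the polygon. Reflection symmetry gives $\kappa(a,b)=\kappa(-b,-a)$.

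Apply (\ref{bianchi}) to three diagonals $\se\prec\sff\prec\sg$ issuing from one vertex of a hexagon. By (\ref{shear}),
\[
(\partial_2\kappa)(a_\se,a_\sff)=(\partial_1\kappa)(a_\sff,a_\sg).
\]
Here $a_\se$ and $a_\sff$ vary freely, while $a_\se+a_\sg$ is a constant which can be prescribed by choosing the side lengths. Thus both sides depend only on $a_\sff$. It follows that $\kappa(a,b)=\alpha(a)+\alpha(b)$ for a distribution $\alpha$, which is even by reflection symmetry. Since $\kappa$ is the mixed derivative of a continuous function, testing in $b$ shows that $\alpha$ has a continuous primitive.

Modifying $V$ by $n$ adds $n'(a)+n'(b)$ to $\kappa$. Take $n$ odd with $n'=-\alpha$. The lifted flows of any one triangulation now commute. So each triangulation has an invariant section, unique up to a constant.

\emph{Step 3: changing a diagonal.} Take a quadrilateral $x$ and a fifth vertex in the arc $(x_4,x_1)$. Let $\xi_{13}$ and $\xi_{24}$ be the invariant sections of the two triangulations with diagonal $x_4x_1$, labelled by their other diagonal. Both are invariant under $V_x$. Hence
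\[
\xi_{13}/\xi_{24}=e^{ih(a(x))}
\]
for a continuous real function $h$, determined up to a constant. If the fifth vertex lies in $(x_1,x_2)$ instead, apply this to $x^+$. The ratio is then $e^{-ih(-a(x))}$, up to a constant.

Now add a vertex in each of these two arcs, and give the sides of the hexagon $\lambda$-length $1$. Let $t,t'$ be the coordinates of the diagonals $x_4x_1$ and $x_1x_2$, so that $a(x)=t-t'$. Restricting to constant $t'$, and then to constant $t$, shows that the argument of the corresponding ratio of sections has both forms
\[
h(t-t')+k_1(t')=-h(t'-t)+k_2(t),
\]
with $k_1,k_2$ continuous. So $h(a)+h(-a)$ is affine. Being even, it is constant.

On $X$ let $\xi_j$ be the section invariant under $F_j$ and $F_{j+1}$. Then $\xi_j/\xi_{j-1}$ is a constant times $e^{ih(a_j)}$, and therefore
\begin{equation}\label{five}
\sum_{j\in\ZZ/5}h(a_j)={\rm const}.
\end{equation}
The analytic wave front set of the $j$-th summand lies in the line spanned by $da_j$ \cite[\S8.5]{Hormander}. These five lines are distinct at every point, so $h$ is real analytic.

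By Bol's bound on the rank of a planar $5$-web \cite{PP}, the analytic solutions $(h_j)$ of $\sum h_j(a_j)={\rm const}$ form, modulo constants, a space of dimension at most $6$. Five independent solutions are the relations (\ref{ptolemy}). For a sixth, put $\vartheta_j=\frac12(a_j\,da_{j+1}-a_{j+1}\,da_j)$. Then
\[
\vartheta_j-\vartheta_{j-1}=d\Lambda(a_j),\qquad
\Lambda(a)=\frac12\int_0^a\Big(\frac{be^b}{1+e^b}-\log(1+e^b)\Big)db ,
\]
so $\sum\Lambda(a_j)$ is constant. The odd function $\Lambda$ is a form of Rogers' dilogarithm, and is not a linear combination of $1$, $a$ and $\log(1+e^a)$. Thus
\[
h(a)=c_1\Lambda(a)+c_2a+c_3\log(1+e^a)+{\rm const}.
\]
Constancy of $h(a)+h(-a)$ gives $c_3=0$, and (\ref{five}) then gives $c_2=0$.

\emph{Step 4.} The five formulas $\nabla\xi_j=ic_1\vartheta_j\xi_j$ therefore define the same connection over $X$. Its curvature is a constant multiple of the area form. Along $F_j(t)$ we have $\vartheta_j=\frac12a_j\,dt$. After the odd modification $n(a)=-c_1a/2$, the lifted flows are the parallel transports of this connection. Stokes' theorem concludes the proof.
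\end{proof}

\subsection{Regularity of the vacuum}

A spatial derivative carries no a priori estimate on $\Omega$. The next proof obtains one by showing that the relative entropy of $\omega$ and $\omega_\beta$ is integrable in $\beta$.

\begin{proposition}\label{holder}
For every $A>0$ there is $C$ such that $d(\phi^x_t)^2\le C|t|$ whenever $|a(x)|\le A$.
\end{proposition}
\begin{proof}
By the spectral theorem for the relative modular operator $\Delta_{\omega_\beta,\omega}$, there is a probability measure $\mu_\beta$ on $\RR$ with
\[
f_\beta(\tau):=\omega(u^\beta_\tau)=\int e^{i\tau y}\,d\mu_\beta(y),\qquad
\int e^{-2\pi y}\,d\mu_\beta(y)=\|\Delta_{\omega_\beta,\omega}^{1/2}\Omega\|^2=1 .
\]
In particular $\int_{y<0}|y|\,d\mu_\beta\le1$. We need to control the positive part as well.

With the notation of Lemma \ref{cocycle}, write
\[
u^\beta_\tau=e^{i\theta(\beta,\tau)}U(\delta_s)V_x(s),\qquad\tau>0,
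\]
with $\theta$ real and continuous. Consider the cocycle identity $u^\beta_{2\tau}=u^\beta_\tau\Ad U(\delta_\tau)(u^\beta_\tau)$. It describes a loop of three flows of a single pentagon, which after the first step is $(0,e^{\tau-w},e^\tau,e^{\tau+w},\infty)$. The three times are $O(\tau)$, uniformly for $\beta$ in compact sets. So the enclosed area is $O(\tau^2)$. By Proposition \ref{phases}, after adding a multiple of $2\pi$ to $\theta$,
\[
\theta(\beta,2\tau)-2\theta(\beta,\tau)=O(\tau^2)\qquad(0<\tau\le1).
\]
Divide by $2\tau$ and sum over successive doublings of $\tau$ until it reaches $[\frac12,1]$. This gives $\theta(\beta,\tau)=O(\tau)$. Hence
\begin{equation}\label{Phi}
f_\beta(\tau)=\Phi(w,s)+O(\tau),\qquad \Phi(w,s):=\omega(V_x(s)).
\end{equation}

By (\ref{sym}), $\Phi$ depends on $x$ only through $w$, and $\Phi(w,-s)=\overline{\Phi(w,s)}$. Thus ${\rm Im}\,\Phi$ has integral zero over the region $0<w<\epsilon$, $|s|<w/2$ with respect to $dw\,ds/w$. By (\ref{ws}), $w/\tau=1+\beta+O(\tau)$ there, and
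\[
\frac{dw\,ds}{w}=\Big(\frac1{1+\beta}+O(\tau)\Big)d\beta\,d\tau .
\]
Up to a set of measure $O(\epsilon^2)$, the region is $-\frac13<\beta<1$, $0<\tau<\epsilon/(1+\beta)$. Integrating the imaginary part of (\ref{Phi}) therefore gives
\[
\int_{-1/3}^1\int\frac{1-\cos\big(\epsilon y/(1+\beta)\big)}{y}\,d\mu_\beta(y)\,\frac{d\beta}{1+\beta}=O(\epsilon^2).
\]
The contribution of $y<0$ is $O(\epsilon^2)$, and the integrand is nonnegative for $y>0$. Divide by $\epsilon^2$ and apply Fatou's lemma:
\[
\int_{-1/3}^1\int|y|\,d\mu_\beta(y)\,d\beta<\infty .
\]

Write $D(a(x),t)=d(\phi^x_t)$. This function is even in each variable and subadditive in $t$. We have
\[
D\big(\log(e^w-1),s\big)^2=1-|f_\beta(\tau)|^2\le2\tau\int|y|\,d\mu_\beta(y).
\]
Integrate over $w<\epsilon$, $|s|<w/3$, and substitute $z=e^w-1$. For small $\epsilon$ we get
\begin{equation}\label{average}
\int_0^\epsilon\int_0^{z/4}D(\log z,t)^2\,dt\,dz\le C\epsilon^3 .
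\end{equation}

This concerns nearly degenerate quadrilaterals. To reach the others, use (\ref{triangle}) at the point $(a_j,a_{j+1})=(a,-\log z)$:
\[
D\big(a,\rho(a,t)\big)\le D(\log z,t)+D\big(\log(z(1+e^{a-t})),t\big).
\]
Square, integrate over $4\epsilon<z<5\epsilon$ and $0<t<\epsilon$, and use (\ref{average}). For $|a|\le A$ and small $t$, the derivative $\partial\rho/\partial t$ lies between positive constants. So $\int_0^\epsilon D(a,t)^2dt\le C\epsilon^2$. Finally, average the square of $D(a,\epsilon)\le D(a,t)+D(a,\epsilon-t)$ over $0<t<\epsilon$. This gives $D(a,\epsilon)^2\le C\epsilon$ for small $\epsilon$, which suffices since $D\le1$.
\end{proof}

We return to the angular coordinate on $S^1$. For a piecewise smooth $C^1$ diffeomorphism $\gamma$, let $\nu(\gamma)$ be the total variation of $(\log\gamma')'$. A bound on $\nu(\gamma)$ also bounds $(\log\gamma')'$ and $\log\gamma'$. By the chain rule, bounds on $\nu$ pass to products and inverses. We say that $\gamma_n\to\gamma$ \emph{boundedly} if $\gamma_n\to\gamma$ in $C^1$ and $\sup_n\nu(\gamma_n)<\infty$.

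\begin{proposition}\label{continuity}
If $\gamma_n\in\G$ tends boundedly to the identity, then $d(\gamma_n)\to0$.
\end{proposition}
\begin{proof}
Let $\gamma\in\G$ with $\nu(\gamma)\le R$. The constants $C$ below depend only on $R$ and on the $\G$-action. Choose a base point, and let $P_k$ be the regular $2^k$-gon through it, with all decorations $1$. Call its sides the edges of level $k$. The edges of level less than $k$ triangulate $P_k$.

Let $(x,y)$ be an arc of small length $h$, on which $(\log\gamma')'$ has variation $v$. Up to $O(h^2)$, the number $\ell_\gamma(x,y)$ is the mean of $\log\gamma'$ over the arc minus the mean of its two endpoint values. Hence $|\ell_\gamma(x,y)|\le Ch(v+h)$, and for large $k$
\begin{equation}\label{levels}
\sum_{\se\ {\rm of\ level}\ k}|\ell_\gamma(\se)|\le C2^{-k}.
\end{equation}

By (P1) and (P2) there is $\gamma_{[k]}\in\G$, with break points in $P_k$, such that $\ell_{\gamma_{[k]}}=\ell_\gamma$ on all edges of level less than $k$. It is unique up to a left M\"obius factor. To pass from $\gamma_{[k]}$ to $\gamma_{[k+1]}$, apply to the polygon $\gamma_{[k]}P_{k+1}$ the flow of each edge $\se$ of level $k$, for the time $\ell_\gamma(\se)$.

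Each arc $K$ of $P_{k-1}$ contains two such edges $\se,\se'$, and their quadrilaterals lie in $\gamma_{[k]}\bar K$. Multiply these two flows by M\"obius elements so that they become trivial outside $\gamma_{[k]}K$, and call the composite $\eta_K$. We may then take
\[
\gamma_{[k+1]}=\Big(\prod_K\eta_K\Big)\gamma_{[k]} .
\]
Put $m_K=|\ell_\gamma(\se)|+|\ell_\gamma(\se')|$. The invariants $a$ of the quadrilaterals used are uniformly bounded, since they differ by bounded amounts from those in the regular polygon. Proposition \ref{holder} and (\ref{levels}) give
\begin{equation}\label{squares}
\sum_Kd(\eta_K)^2\le C\sum_Km_K\le C2^{-k}.
\end{equation}

Suppose $|\log\gamma_{[k]}'|\le1$. Then the five points of $\gamma_{[k]}(P_{k+1}\cap\bar K)$ have consecutive distances comparable to $2^{-k}$. After rescaling they range over a compact set of configurations, so $|\log\eta_K'|\le Cm_K\le C2^{-k}$. Hence, if $k_0$ is large in terms of $R$ and $|\log\gamma_{[k_0]}'|\le\frac12$, induction gives $|\log\gamma_{[k]}'|\le1$ for all $k\ge k_0$. Assume that this is the case.

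Number the arcs $K$ cyclically, and divide them into residue classes modulo $M=2^{\lfloor k/2\rfloor}$. The supports of the $\eta_K$ have length at most $C2^{-k}$. Within one class they are at distance at least $C^{-1}M2^{-k}$. By Proposition \ref{cluster} and induction on the number of factors, the product over one class satisfies
\[
d\Big(\prod\eta_K\Big)\le\Big(\sum d(\eta_K)^2\Big)^{1/2}+\frac CM\sum d(\eta_K).
\]
Sum over the $M$ classes, and use (\ref{squares}) and the Cauchy--Schwarz inequality:
\begin{equation}\label{step}
d\big(\gamma_{[k+1]}\gamma_{[k]}^{-1}\big)\le C\big(M^{1/2}+2^{k/2}M^{-1}\big)2^{-k/2}\le C2^{-k/4}.
\end{equation}

All these estimates are uniform in the base point, which we now choose. Let $\gamma$ have $m\ge1$ break points. For each $k$, at least half of all base points have the property that every break point is at distance at least $2\pi2^{-k}/(4m)$ from $P_k$. So some base point has this property for infinitely many $k$. For large $k$ of this kind, add the break points to $P_k$. On the resulting triangulated polygon, $\ell_\gamma$ and $\ell_{\gamma_{[k]}}$ differ only on $m$ edges of level $k$. Thus $\gamma\gamma_{[k]}^{-1}$ is, up to $\mob$, a product of $m$ flows, with times tending to zero and invariants bounded independently of $k$. Hence $d(\gamma\gamma_{[k]}^{-1})\to0$ along this subsequence, and (\ref{step}) gives
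\[
d(\gamma)\le d(\gamma_{[k_0]})+C2^{-k_0/4}.
\]

Now take $\gamma=\gamma_n$ with $k_0$ fixed. Then $\gamma_{[k_0]}$ can be taken to be a product of $2^{k_0}-3$ flows of $P_{k_0}$ whose times tend to zero, uniformly in the base point. So the assumption on $\gamma_{[k_0]}'$ holds for large $n$, and $\limsup_nd(\gamma_n)\le C2^{-k_0/4}$. Let $k_0\to\infty$.
\end{proof}

\begin{lemma}\label{density}
Every $\gamma\in\diff$ is a bounded limit of elements of $\G$. The bound on $\nu$ can be taken uniform for $\gamma$ in a neighbourhood of the identity.
\end{lemma}
\begin{proof}
Take $n$ equally spaced points $x_j$, with $n$ odd, and put $h=2\pi/n$. Then $\ell_j:=\ell_\gamma(x_j,x_{j+1})=h^2q(x_j,h)$ with $q$ smooth, because $\ell_\gamma$ is smooth, symmetric and zero on the diagonal. Therefore $\epsilon_j=\sum_{i=0}^{n-1}(-1)^i\ell_{j+i}$ is $O(h^2)$, and $\epsilon_j+\epsilon_{j+1}=2\ell_j$. By (P1) there is $\gamma_n\in\G$, with break points among the $x_j$, such that $\gamma_n(x_j)=\gamma(x_j)$ and $\gamma_n'(x_j)=e^{\epsilon_j}\gamma'(x_j)$.

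In local projective coordinates its $j$-th piece $g$ is given by
\[
\frac1{g(y)-g(x_j)}=\frac1{g'(x_j)(y-x_j)}+b .
\]
Setting $y=x_{j+1}$ gives $b=-\gamma''(x_j)/(2\gamma'(x_j)^2)+O(h)$. So $g$ is within $O(h)$, in $\mob$, of the M\"obius map with the same $2$-jet as $\gamma$ at $x_j$. Hence $\gamma_n\to\gamma$ in $C^1$. Consecutive pieces differ by $O(h)$, so $\nu(\gamma_n)$ is bounded. The constants depend on finitely many derivatives of $\gamma$ and on $\min\gamma'$.
\end{proof}

\subsection{Nets on the circle}

\begin{theorem}\label{main}
A strongly additive M\"obius covariant net $\A$ is diffeomorphism covariant if and only if it is split and each inclusion (\ref{two}) admits an n.s.f. operator-valued weight.
\end{theorem}
\begin{proof}
Assume the two conditions, and let $U$ be the action given by Proposition \ref{action}. Suppose that $\gamma_n\in\G$ has $\nu(\gamma_n)$ bounded and tends to the identity in $C^1$ on $\bar I$. By (P3), for large $n$ there are $\tilde\gamma_n\in\G$ which agree with $\gamma_n$ on $I$, are supported in a fixed interval $K$, and tend boundedly to the identity. By Proposition \ref{continuity}, $U(\tilde\gamma_n)$ has representatives $W_n\in\A(K)$ with $W_n\Omega\to\Omega$. Since $\Omega$ is cyclic for $\A(K)'$, $W_n\to1$ strongly. Thus
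\begin{equation}\label{local}
\Ad U(\gamma_n)(Y)\to Y\quad\hbox{strongly},\qquad Y\in\A(I).
\end{equation}
If $\gamma_n$ tends boundedly to the identity on the whole circle, choose representatives of $U(\gamma_n)$ that converge to $1$ on $\Omega$. By (\ref{local}) they converge to $1$ on $\A(I)\Omega$. Hence $U(\gamma_n)\to1$ in $PU(\HH)$.

Given $\gamma\in\diff$, choose $\gamma_n\to\gamma$ as in Lemma \ref{density}. Both $\gamma_n^{-1}\gamma_m$ and $\gamma_n\gamma_m^{-1}$ tend boundedly to the identity as $n,m\to\infty$. A Polish group is complete in its two-sided uniformity, so $U(\gamma):=\lim U(\gamma_n)$ exists. It is independent of the sequence. It is therefore multiplicative and extends $U|_\mob$. The uniform bound in Lemma \ref{density} and a diagonal argument give continuity at the identity.

Next, $\Ad U(\gamma)(\A(I))\subset\A(K)$ for every $K\supset\gamma\bar I$. Continuity of the net from outside, applied also to $\gamma^{-1}$, gives covariance. If $\gamma$ is trivial on $I$, then $\Ad U(\gamma)$ is trivial on $\A(I)$ by (\ref{local}). So $\A$ is diffeomorphism covariant.

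Conversely, let $\A$ be diffeomorphism covariant, with stress-energy tensor $T$. It is split by \cite{MTW}. The vector field $f$ generating $\phi^x$ has Fourier coefficients $O(|n|^{-3})$. Its mollifications $f_k$ therefore converge to $f$ in the norm $\sum(1+|n|^{3/2})|\hat f_n|$. By \cite[\S4]{CW}, this implies that $T(f)$ is essentially self-adjoint and that $e^{itT(f_k)}\to e^{itT(f)}$ strongly. On a compact subinterval of $I_j$, the $f_k$ are eventually M\"obius vector fields converging to $f|_{I_j}$. So $e^{2\pi itT(f)}$ implements $\phi^x_{2\pi t}$. In the notation of the proof of Proposition \ref{action}, it induces $\sigma^\chi_{-t}$ on $M'$ and $\sigma_t^{\omega_1\otimes\omega_3}$ on $N$. Now (W1) and (W2) give the operator-valued weight.
\end{proof}

\begin{corollary}\label{rational}
Every completely rational M\"obius covariant net is diffeomorphism covariant.
\end{corollary}
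\begin{proof}
The index of (\ref{two}) is independent of the four points \cite[Prop.~5]{KLM}. So each of these inclusions has a faithful normal conditional expectation.
\end{proof}

Henriques and Tener proved that every diffeomorphism covariant net is generated by a unitary vertex operator algebra \cite{HT,HT2}. This therefore holds for every completely rational net. The split property cannot be dropped from Corollary \ref{rational}: an infinite tensor product of nontrivial holomorphic nets is strongly additive and has index $1$ in (\ref{two}), but it is not diffeomorphism covariant \cite{CW}.

\begin{corollary}\label{intersection}
Let $\{\B_i\}$ be any family of finite index M\"obius covariant subnets of a completely rational net $\A$. Then $\bigcap_i\B_i(I)$ contains $U(\gamma)$ for every diffeomorphism $\gamma$ supported in $I$, and is an irreducible subfactor of $\A(I)$.
\end{corollary}
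\begin{proof}
By \cite{Longo}, each $\B_i$ is strongly additive, $\B_i(I)\subset\A(I)$ is irreducible, and its unique normal conditional expectation preserves $\omega$. Strong additivity shows that $\Ad U(\gamma_\beta)$ preserves $\B_i(I_+)$. It therefore commutes with the expectation, which then also preserves $\omega_\beta$. Hence $u^\beta_\tau\in\B_i(I_+)$.

By Lemma \ref{cocycle}, covariance and the group law, $\B_i(I)$ contains $U(g\phi^x_t)$ whenever $x\subset\bar I$, $g\in\mob$ and $g\phi^x_t$ is trivial on $I'$. By (P2), such maps generate all elements of $\G$ supported in $I$. Lemma \ref{density}, (P3) and continuity from outside give the same conclusion for smooth $\gamma$. So the intersection contains the Virasoro subnet, whose local algebras have trivial relative commutant \cite[Prop.~3.7]{CarpiVir}.
\end{proof}

By \cite{Carpi}, the Jones projection of this irreducible subfactor is the infimum of the Jones projections of the $\B_i$.

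\subsection{Nets in two dimensions}

Write the Einstein cylinder as $\RR^2/\ZZ\varpi$, where $\varpi=(2\pi,2\pi)$ and both null coordinates $(u,v)$ increase in the positive space direction. Order $\RR^2$ componentwise. For $p<q<p+\varpi$, the double cone $O(p,q)$ is the open rectangle with corners $p$ and $q$. Its causal complement is $O(q,p+\varpi)$. A \emph{chain} is a sequence $p_1<\dots<p_n<p_{n+1}=p_1+\varpi$, with $p_j=(u_j,v_j)$. We put $O_j=O(p_j,p_{j+1})$.

Let $\B$ be a local net on the double cones of the cylinder, acting on a separable Hilbert space. We call it M\"obius covariant if it is covariant under a positive energy representation $U$ of $\widetilde\mob\times\widetilde\mob$, in which rotation by $\varpi$ is trivial, and has a cyclic vacuum $\Omega$, unique up to a scalar. The standard facts of Section 2 hold for double cones \cite{BGL,KL2}. In our coordinates the modular group of a double cone acts by the two chiral modular flows, with opposite times.

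The split property is defined as before, for double cones with spacelike separated closures. Strong additivity means $\B(O(p,q))\vee\B(O(q,q'))=\B(O(p,q'))$. Diffeomorphism covariance is also defined as before, with the product of two copies of the universal cover of $\diff$. Each chain of four points gives an inclusion
\begin{equation}\label{two2}
\B(O_1)\vee\B(O_3)\subset\big(\B(O_2)\vee\B(O_4)\big)' .
\end{equation}

\begin{theorem}\label{twodim}
Let $\B$ be a split M\"obius covariant net on the cylinder. If equality holds in (\ref{two2}) for every chain, then $\B$ is diffeomorphism covariant. The same is true if $\B$ is strongly additive and each inclusion (\ref{two2}) has finite index or, more generally, admits an n.s.f. operator-valued weight.
\end{theorem}
\begin{proof}
The first hypothesis implies strong additivity. Indeed, an operator commuting with $\B(O_2)$ and $\B(O(p_3,p_5))$ then lies in $\B(O_1)\otimes\B(O_3)$ and commutes with the factor $\B(O_3)$. So it lies in $\B(O_1)$. We may therefore work under the last hypothesis.

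Say that a unitary implements a pair of lifted elements of $\G$ \emph{along a chain} if, on each $O_j$, the pair is a M\"obius transformation and the unitary acts accordingly on $\B(O_j)$. By strong additivity, such a unitary is unique up to a phase. Points can be added to the chain, and points where neither map has a break can be removed. As in Proposition \ref{action}, a spatial derivative implements $\phi^u_t\times\phi^v_{-t}$ along any chain of four points, where $u=(u_j)$ and $v=(v_j)$. We always lift a flow so that it fixes its vertices.

\emph{Step 1: separating the two flows.} Add a fifth point in $O_4$. We obtain two pentagons, labelled so that $F_j$ is the flow of the original four points. Let $a$ and $\bar a$ be their invariants $a_j$. Apply in succession
\[
F_{j+1}(t)\times F_{j+1}(-t),\qquad F_{j-1}(t)\times F_{j-1}(-t),\qquad F_j(t')\times F_j(-t'),
\]
with $t'=\rho(\bar a,-t)$. By (\ref{triangle}), the composite equals $\phi^u_{R(t)}\times{\rm id}$ up to a M\"obius factor, where $R(t)=\rho(a,t)+\rho(\bar a,-t)$. The function $R$ is strictly concave and vanishes at $0$, so its range generates $\RR$. Hence every $\phi^u_t\times{\rm id}$ is implemented along the original chain.

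These implementers form a homomorphism $\RR\to PU(\HH)$. Its graph is closed, because the defining relations on the $\B(O_j)$ pass to limits. It is therefore continuous, by the closed graph theorem for Polish groups.

\emph{Step 2: independence of the $v_j$.} Let $W$ and $W'$ implement $\phi^u_t\times{\rm id}$ along two chains which differ only in their first points $p_1=(u_1,v_1)$ and $p_1'=(u_1,v_1')$, with $v_1<v_1'$. Let $N$ be the commutant of the algebras of all double cones contained in
\[
(u_1,u_1+2\pi)\times(v_1',v_1+2\pi).
\]
By strong additivity and continuity from inside, $W$ and $W'$ act in the same way on these algebras. So $Z=W^*W'\in N$. By Haag duality, $N$ is contained in the algebras of both
\[
O_+=(u_1,u_2)\times(v_1,v_1')\quad\hbox{and}\quad O_-=(u_4-2\pi,u_1)\times(v_1,v_1').
\]

We use a standard observation. Suppose that a one-parameter unitary group with positive or negative generator fixes $\Omega$, and normalizes a von Neumann algebra for which $\Omega$ is separating. Then it acts trivially on that algebra. Indeed, on the cyclic subspace it commutes with the modular conjugation, so its spectrum there is symmetric. We also recall that a vector fixed by a translation or dilation subgroup of $\widetilde\mob$ is fixed by the whole group \cite{GL}.

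The $u$-translations fixing $u_1$ normalize $N$. Hence the first copy of $\widetilde\mob$ fixes $N\Omega$ pointwise. Those of its elements that fix $u_1$ normalize $N$, and so fix $N$ pointwise. Now $W$ acts on $\B(O_+)$ by such an element, and so does $W'$ on $\B(O_-)$. Thus $Z$ is central in $N$.

The modular group of $\B(O_+)$ preserves $N$. It therefore restricts to the modular group of $N$ and fixes $Z$. So $Z\Omega$ is also fixed by a $v$-dilation subgroup, hence by both M\"obius groups, and $Z$ is a scalar. Any two chains with the same $u_j$ are connected by moves of one $v_j$ at a time. Thus $W$ is independent of the $v_j$, up to a phase.

\emph{Step 3: the chiral net.} It follows that $W$ acts as $\Ad U(g\times1)$ on the algebra of \emph{every} double cone $I\times K$ such that $\phi^u_t=g$ on $I$. As in Proposition \ref{action}, we obtain a projective representation $\gamma\mapsto U(\gamma\times1)$ of the group $\widetilde\G$ of lifts of elements of $\G$. It is characterized by the same property, and $\B$ is covariant under it. If $\gamma$ is supported in $I+2\pi\ZZ$, Haag duality shows that $U(\gamma\times1)$ is represented in
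\[
\A(I):=\bigcap_K\B(I\times K).
\]

These algebras form a local net on $S^1$. By the observation in Step 2, the second copy of $\widetilde\mob$ fixes them pointwise. On the subspace $\HH_0$ that they generate from $\Omega$, the $u$-rotation by $2\pi$ is therefore trivial, and $\A$ is a M\"obius covariant net. The group $\widetilde\G$ is generated by $\widetilde\mob$ and localized elements, so it preserves $\HH_0$. There it defines a local $\G$-action: (G1) is inherited from $\B$, and (G2) follows from Step 1. Property (G3) follows from uniqueness of implementers, applied to the modular conjugation of $\B((0,\pi)^2)$.

Proposition \ref{continuity} involves only the vacuum vector, so it holds for $U(\gamma\times1)$ on $\HH$. The extension argument in Theorem \ref{main} now applies with lifts in place of diffeomorphisms and $\B(I\times K)$ in place of $\A(I)$. It gives a continuous, covariant and local action of the universal cover of $\diff$ in the variable $u$. By space reflection the same holds for $v$. The two actions of $\widetilde\G$ commute in $PU(\HH)$ by uniqueness of implementers, and so do their limits.
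\end{proof}

\end{document}
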